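\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exes}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Sym}{\mathcal S(m)}
\newcommand{\USC}{\mathrm{USC}}
\newcommand{\LSC}{\mathrm{LSC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Comparison principles in sub-Riemannian geometry]{Comparison principles for mean curvature flow and quasilinear equations in sub-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove comparison principles for quasilinear equations in which the partial derivatives are replaced by smooth vector fields.

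Comparison holds for the level set equation of \emph{horizontal mean curvature flow}, with no restriction on characteristic points, whenever there is a Riemannian metric \emph{adapted} to the vector fields. This covers all Lie groups, in particular all Carnot groups, and all contact manifolds. An explicit example shows that H\"ormander's condition alone is not enough.

For the \emph{infinite Laplacian}, H\"ormander's condition is enough. Jensen's uniqueness theorem holds for every bracket generating system, and the viscosity solutions are exactly the absolutely minimizing Lipschitz functions. For the \emph{$q$-Laplacian} with $q\ge2$, in the same generality, viscosity solutions are weak solutions and are unique.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to establish \emph{comparison principles} for equations which have constant coefficients with respect to a system of non-commuting vector fields.

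In $\R^n$, Cirant, Harvey, Lawson and Payne \cite{CHLP} derive comparison from duality and monotonicity. The analytic step in their method is regularization by sup convolution, which rests on translation invariance. They single out three operators for which no monotonicity cone with interior exists: the minimal surface operator, the $q$-Laplacian and the infinite Laplacian. In $\R^n$ these can still be handled by using translations \cite{BB01}. In sub-Riemannian geometry there may be no translations. Even when there are, the horizontal gradient of a function can vanish at a point where its differential does not. Because of these two difficulties, comparison for equations of this kind has been known only in special cases. We settle the question for mean curvature flow on Lie groups and contact manifolds, and for the $q$-Laplacian, $2\le q\le\infty$, on all sub-Riemannian manifolds.

\subsection{The Horizontal Setting}

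Let $M$ be a connected smooth manifold and let $X_1,\dots,X_m$ and $V$ be smooth vector fields on $M$. They need not be linearly independent. The \emph{horizontal gradient} and \emph{horizontal hessian} of a $C^2$ function are
$$
Xu:=(X_1u,\dots,X_mu)\in\R^m,\qquad X^2u:=\big(\tfrac12(X_iX_j+X_jX_i)u\big)\in\Sym ,
$$
where $\Sym$ is the space of symmetric $m\times m$ matrices. A point where $Xu=0$ is called \emph{characteristic}. \emph{H\"ormander's condition} asks that the $X_i$ and their iterated brackets span every tangent space. It is assumed only where stated.

By \emph{comparison} on an open set $\Omega\subset\subset M$ we mean that
$$
u\le v\ \text{ on }\partial\Omega\quad\Longrightarrow\quad u\le v\ \text{ on }\Omega
$$
for all viscosity subsolutions $u\in\USC(\Ob)$ and supersolutions $v\in\LSC(\Ob)$. For evolution equations the parabolic boundary is used.

\subsection{Mean Curvature Flow}

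The level set equation of horizontal mean curvature flow is
\begin{equation}\label{MCF}
u_t=\tr X^2u-\frac{\la X^2u\,Xu,Xu\ra}{|Xu|^2}+Vu .
\end{equation}
If the curvature is computed with respect to a smooth volume, then $V=\sum(\dv X_i)X_i$. This vanishes on a Carnot group. The equation is undefined at characteristic points, and they cannot be avoided: every smooth sphere in the Heisenberg group $\mathbb H^1$ has one.

We call a Riemannian metric \emph{adapted} if geodesics which start orthogonal to all the $X_i$ remain so, in a quantitative sense (Definition \ref{def:adapted}). An adapted metric exists for any left invariant fields on a Lie group, for any fields spanning the kernel of a contact form, and for the Grushin and Martinet models.

\medskip\noindent
{\bf Theorem \ref{thm:general}.\ (The General Comparison Theorem).} {\em If $M$ has an adapted metric, then comparison holds for \eqref{MCF} on $\Omega\times(0,T)$ for every $\Omega\subset\subset M$. The same is true for every isotropic operator in the sense of Definition \ref{def:iso}, including the normalized $q$-Laplacians for $1\le q\le\infty$.}
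\medskip

It follows that the level set flow of compact sets exists, is unique, and is independent of the defining function, on every Lie group and on every compact contact manifold (Theorem \ref{thm:flow}). Some hypothesis on the fields is needed.

\medskip\noindent
{\bf Theorem \ref{thm:fail}.\ (Failure of Comparison).} {\em The fields $\partial_y$ and $\partial_\theta+(z+y^2)\partial_z$ on $S^1\times\R^2$ satisfy H\"ormander's condition. Comparison for \eqref{MCF} holds on all small domains, but fails on a large one. For $\partial_y$ and $(z+y^2)\partial_z$ on $\R^2$ it fails on arbitrarily small domains.}

\subsection{The Infinite Laplacian and the $q$-Laplacian}

For the operators
$$
\Delta_\infty u:=\la X^2u\,Xu,Xu\ra\qquad\text{and}\qquad
\Delta_qu:=\dv\Big(\sum_i|Xu|^{q-2}(X_iu)X_i\Big)
$$
no adapted metric is required. In both theorems below, $\Omega\subset\subset M$ has nonempty boundary.

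\medskip\noindent
{\bf Theorem \ref{thm:inf}.\ (Comparison for the Infinite Laplacian).} {\em Under H\"ormander's condition, comparison holds for $\Delta_\infty u=0$ on $\Omega$. For a complete system of fields, the subsolutions are exactly the functions which satisfy comparison from above with Carnot--Carath\'eodory cones.}

\medskip\noindent
{\bf Theorem \ref{thm:q}.\ (Comparison for the $q$-Laplacian).} {\em Let $2\le q<\infty$. A continuous function is a viscosity subsolution of $\Delta_qu=0$ if and only if it is a weak subsolution. Under H\"ormander's condition, comparison holds on $\Omega$ for continuous subsolutions and supersolutions.}

\subsection{Outline of the Method}

In each case the work lies in choosing the penalty which replaces $|x-y|^2/\e$.

For mean curvature flow we first move $x$ by the flow of $\sum a_iX_i$, at the cost $|a|^{2+\e}/\e$, and then pay for the remaining distance to $y$ in the adapted metric. At a maximum point, the horizontal gradients of the two functions are close to $(\kappa\pm W)a$, where $\kappa\ge0$ is a number and $W$ is an antisymmetric matrix made from brackets. If $a\ne0$, they differ by the Cayley transform of $W$, which is a rotation. The second variation of the penalty vanishes, to leading order, along this same rotation. If $a=0$, both points are characteristic, and the hessians have the right signs because the exponent exceeds $2$.

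For the other two operators we transport the penalty by the vector fields. For $\Delta_\infty$ it is carried along an optimal path, which produces a smooth test function. For $\Delta_q$ its Taylor coefficients become new independent variables, which are integrated out at the end.

\subsection{Earlier Work and Limits of the Results}

The level set flow in $\R^n$ is due to Evans--Spruck \cite{ES91} and Chen--Giga--Goto \cite{CGG91}. The use of a superquadratic penalty at vanishing gradients comes from those papers. Ilmanen \cite{Il92} treated Riemannian manifolds. The sub-Riemannian flow appears in the model of the visual cortex of Citti--Sarti \cite{CS06}. In Carnot groups, Capogna--Citti \cite{CC09} proved existence and two special cases of comparison. Dirr--Dragoni--von Renesse \cite{DDR10} gave a stochastic representation. Ferrari--Liu--Manfredi \cite{FLM14} proved comparison in $\mathbb H^1$ under axial symmetry. Baspinar--Citti \cite{BC19} proved uniqueness of vanishing viscosity limits in step two Carnot groups and in $SE(2)$. To our knowledge, comparison for arbitrary viscosity solutions was open even in $\mathbb H^1$.

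Uniqueness for $\Delta_\infty$ in $\R^n$ is Jensen's theorem \cite{Je93}, and the characterization by cones is due to Crandall--Evans--Gariepy \cite{CEG01}. Uniqueness was extended to the Heisenberg group and to Grushin spaces by Bieske \cite{Bi02,Bi05}, and to Carnot groups by Wang \cite{Wa07}. Wang's sup convolution by group translations is the model for our adapted metrics. Comparison principles for Martinet fields are the subject of the recent paper of Bieske--Bowen \cite{BB26}. For general H\"ormander fields, absolute minimizers were known to be viscosity solutions \cite{Wa07}, and absolutely minimizing Lipschitz extensions are unique in length spaces \cite{PSSW09}. What we add is the passage from the differential inequality to cones. The step from cones to comparison is the argument of Armstrong--Smart \cite{AS10}.

The equivalence of viscosity and weak solutions for $\Delta_q$ is due to Juutinen--Lindqvist--Manfredi \cite{JLM01} in $\R^n$. See Bieske \cite{Bi06,Bi12} for the Heisenberg group and Carnot groups, and Ishii \cite{Is95} for $q=2$. Our passage from an almost everywhere inequality to a weak one follows Julin--Juutinen \cite{JJ12}.

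We do not claim that an adapted metric is necessary for comparison. Theorem \ref{thm:q} does not cover the range $1<q<2$, nor discontinuous subsolutions.

\section{Horizontal Jets and Adapted Metrics}

For $b\in\R^m$ put $X_b:=\sum b_iX_i$, and write $e^{sX_b}$ for its flow. For a $C^2$ function $\varphi$,
\begin{equation}\label{flow}
\varphi(e^{sX_b}x)=\varphi(x)+s\la X\varphi(x),b\ra+\tfrac12s^2\la X^2\varphi(x)b,b\ra+o(s^2).
\end{equation}
For a covector $\omega$ put $\xi(\omega):=(\omega(X_1),\dots,\omega(X_m))$, so that $X\varphi=\xi(d\varphi)$.

Functions in $\USC$ take values in $[-\infty,\infty)$, and $\LSC=-\USC$. A $C^2$ function $\varphi$ is an \emph{upper test function} for $u$ at $x$ if $u(x)$ is finite and $u-\varphi$ has a local maximum at $x$. It is a \emph{limiting} upper test function at $x$ if its first and second derivatives at $x$ are limits of those of upper test functions at points $x_j\to x$ with $u(x_j)\to u(x)$. Lower test functions are defined in the same way.

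Two lemmas will be used in coordinate charts. The first is \cite[Theorem 3.2]{CIL92}.

\begin{lem}[The Theorem on Sums]\label{lem:sums}
Let $u\in\USC$, $v\in\LSC$ and $\Phi\in C^2$, and suppose that $u(y)-v(x)-\Phi(x,y)$ has a finite local maximum at $(\bar x,\bar y)$. For each $\mu>0$ there are a limiting upper test function $\varphi$ for $u$ at $\bar y$ and a limiting lower test function $\psi$ for $v$ at $\bar x$ such that $\varphi(y)-\psi(x)-\Phi(x,y)$ has zero gradient, and hessian at most $\mu I$, at $(\bar x,\bar y)$.
\end{lem}

The second removes auxiliary variables from a penalty.

\begin{lem}[The Elimination Lemma]\label{lem:elim}
Suppose that $w(y)-\Xi(y,a)$ has a finite local maximum at $(\bar y,\bar a)$, where $\Xi$ is $C^2$. For each $\mu>0$ there is a quadratic polynomial $\Phi$ such that $w-\Phi$ has a local maximum at $\bar y$ and, for every $C^2$ curve $(y(s),a(s))$ through $(\bar y,\bar a)$,
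$$
\frac{d}{ds}\Phi(y)=\frac{d}{ds}\Xi(y,a),\qquad
\frac{d^2}{ds^2}\Phi(y)\le\frac{d^2}{ds^2}\Xi(y,a)+\mu\big(|\dot y|^2+|\dot a|^2\big)\qquad\text{at }s=0.
$$
\end{lem}

\begin{proof}
Let $T$ be the second order Taylor polynomial of $\Xi$ plus $\frac\mu2(|y-\bar y|^2+|a-\bar a|^2)$. Then $T\ge\Xi$ near $(\bar y,\bar a)$. Since $\Xi(\bar y,\cdot)$ has a local minimum at $\bar a$, the polynomial $T(\bar y,\cdot)$ is strictly convex with minimum at $\bar a$. Hence $\Phi(y):=\min_aT(y,a)$ is a quadratic polynomial, and the minimum is attained at an affine function $a(y)$ with $a(\bar y)=\bar a$. Near $\bar y$ we have $w(y)-\Phi(y)\le w(y)-\Xi(y,a(y))$, with equality at $\bar y$. This gives the local maximum. The other claims hold because $T-\Phi\ge0$, with equality at $(\bar y,\bar a)$.
\end{proof}

\begin{defn}\label{def:adapted}
A Riemannian metric $g$ on $M$ is \emph{adapted} to $X_1,\dots,X_m$ if for each compact $K\subset M$ there is a constant $C$ such that
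\begin{equation}\label{adapted}
\Big|\frac d{ds}\,\xi(\omega(s))\Big|\le C\,|\xi(\omega(s))|,\qquad\text{where }\omega(s):=g(\dot\gamma(s),\cdot),
\end{equation}
for every unit speed geodesic $\gamma$ in $K$.
\end{defn}

The $X_i$ need not be orthonormal for $g$.

\begin{prop}\label{prop:Z}
Suppose that $Z_1,\dots,Z_k$ are smooth vector fields which, together with the $X_i$, span every tangent space. Suppose also that each $[Z_j,X_i]$ is a combination of $X_1,\dots,X_m$ with locally bounded coefficients. Then the metric with dual norm $|\omega|^2=\sum\omega(X_l)^2+\sum\omega(Z_j)^2$ is adapted.
\end{prop}

\begin{proof}
The geodesic flow is the Hamiltonian flow of $\frac12|\omega|^2$. Therefore
$$
\frac d{ds}\,\omega(X_i)=\sum_l\omega(X_l)\,\omega([X_l,X_i])+\sum_j\omega(Z_j)\,\omega([Z_j,X_i]).
$$
When $|\omega|=1$, each term is bounded by $C|\xi(\omega)|$.
\end{proof}

\begin{exes}\label{exes}
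The proposition applies in the following cases.
\begin{enumerate}
\item (Lie groups.) The $X_i$ are left invariant. Take the $Z_j$ to be a basis of right invariant fields, so that $[Z_j,X_i]=0$.
\item (Contact manifolds.) The $X_i$ span the kernel of a contact form. Take the Reeb field. Its flow preserves the kernel, and it need not preserve the sub-Riemannian metric.
\item (Grushin and Martinet fields.) For $\partial_y,\ c(y)\partial_z$ on $\R^2$, and for $\partial_y,\ \partial_x+c(x,y)\partial_z$ on $\R^3$, take $Z=\partial_z$.
\item (Riemannian manifolds.) If the $X_i$ span every tangent space, take $k=0$.
\end{enumerate}
\end{exes}

\section{The Comparison Principle for Isotropic Operators}

\subsection{Isotropic operators and their subsolutions}

\begin{defn}\label{def:iso}
An \emph{isotropic operator} is a continuous function $F:S^{m-1}\times\Sym\to\R$, with $F(\nu,0)=0$, which has the following two properties for some $\Lambda>0$:
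\begin{itemize}
\item[(P)] $F(\nu,A)\le F(\nu,B)+\Lambda t$ whenever $A\le B+tI$ and $t\ge0$;
\item[(I)] $F(R\nu,RAR^T)=F(\nu,A)$ for every $R\in O(m)$.
\end{itemize}
\end{defn}

Examples are the mean curvature operator $\tr A-\la A\nu,\nu\ra$, the normalized $q$-Laplacians $\tr A+(q-2)\la A\nu,\nu\ra$ with $q\ge1$, and the normalized infinite Laplacian $\la A\nu,\nu\ra$.

For $p\ne0$ put $\overline F(p,A)=\underline F(p,A):=F(p/|p|,A)$. For $p=0$ put
$$
\overline F(0,A):=\Lambda\max\{\lambda_{\max}(A),0\},\qquad
\underline F(0,A):=\Lambda\min\{\lambda_{\min}(A),0\}.
$$
By (P), $\overline F$ is upper semicontinuous and $\underline F$ is lower semicontinuous.

\begin{defn}\label{def:sub}
Let $f\in C(\Ob\times\R)$. A function $u\in\USC(\Omega)$ is a \emph{subsolution} of
\begin{equation}\label{eq}
F\big(Xu/|Xu|,\,X^2u\big)+Vu=f(x,u)
\end{equation}
if $\overline F(X\varphi,X^2\varphi)+V\varphi\ge f(x,u(x))$ at $x$, for every $x\in\Omega$ and every upper test function $\varphi$ at $x$. \emph{Supersolutions} are defined using $\underline F$, lower test functions and the reverse inequality.
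\end{defn}

By semicontinuity these inequalities also hold for limiting test functions. The parabolic equation
\begin{equation}\label{peq}
u_t=F\big(Xu/|Xu|,\,X^2u\big)+Vu
\end{equation}
is the case of \eqref{eq} on $M\times\R$ with drift $V-\partial_t$ and $f=0$. If $g$ is adapted on $M$, then the product metric is adapted on $M\times\R$.

\begin{rem}\label{rem:usual}
The \emph{usual} definition takes $\max_\nu F(\nu,A)$ and $\min_\nu F(\nu,A)$ at $p=0$. For \eqref{MCF}, the definitions in \cite{ES91,CC09} allow all $|\nu|\le1$ there. Both are more restrictive than Definition \ref{def:sub}, if we take $\Lambda=m$ for \eqref{MCF}. Our comparison results therefore apply to each of these notions.
\end{rem}

\subsection{The maximum principle for differences}

\begin{thm}\label{thm:max}
Suppose that $M$ has an adapted metric $g$, that $F$ is isotropic, and that $\Omega\subset\subset M$. Let $u\in\USC(\Ob)$ be a subsolution of \eqref{eq} with right hand side $f_1$, and let $v\in\LSC(\Ob)$ be a supersolution with right hand side $f_2$. If $\max_{\Ob}(u-v)>\max_{\partial\Omega}(u-v)$, then
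$$
f_1(x_0,u(x_0))\le f_2(x_0,v(x_0))
$$
at some maximum point $x_0$ of $u-v$.
\end{thm}

\begin{proof}
Constants $C$, and those implied by $O(\cdot)$, are independent of $\e$.

\medskip\noindent{\bf Step 1.\ (The penalty).}
Fix $r_0\in(0,1]$ such that $e^{X_a}x$ is defined for $|a|\le r_0$ and $x$ near $\Ob$. For $0<\e<1$ put
\begin{equation}\label{Xi}
\Xi(x,y,a):=\frac1\e\left(\frac12\,d_g\big(e^{X_a}x,\,y\big)^2+\frac{|a|^{2+\e}}{2+\e}\right).
\end{equation}
From now on $(x,y,a)$ denotes a maximum point of $u(y)-v(x)-\Xi$ on $\Ob\times\Ob\times\{|a|\le r_0\}$. Put
$$
z:=e^{X_a}x,\qquad\rho:=|a|+d_g(z,y).
$$
The maximum is at least $\max(u-v)$. Hence $\Xi(x,y,a)$ is bounded and $\rho\to0$ as $\e\to0$. Pass to a sequence $\e\to0$ along which $x$ and $y$ tend to a point $x_0$. By semicontinuity, $x_0$ is a maximum point of $u-v$, so that $x_0\in\Omega$, and
$$
u(y)\to u(x_0),\qquad v(x)\to v(x_0),\qquad\Xi(x,y,a)\to0.
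$$
Either $|a|\le\e$, or $|a|^\e\ge\e^\e\ge\frac12$. It follows that
\begin{equation}\label{small}
\rho^2/\e\to0 .
\end{equation}
We work in a chart about $x_0$. For small $\e$ the maximum is interior, and $\Xi$ is $C^2$ near it.

\medskip\noindent{\bf Step 2.\ (First derivatives).}
Define covectors at $y$, $z$ and $x$ by
$$
\omega_y:=d_y\Xi,\qquad\omega_z:=-\frac1{2\e}\,d_z\big(d_g(z,y)^2\big),\qquad\omega_x:=-d_x\Xi=(e^{X_a})^*\omega_z .
$$
The covectors $\omega_z$ and $\omega_y$ are dual to the initial and final unit tangents of the geodesic from $z$ to $y$, multiplied by $d_g(z,y)/\e$. Hence all three covectors are $O(\rho/\e)$, and their coordinates differ by $O(\rho^2/\e)$. In particular,
\begin{equation}\label{drift}
\omega_y(V)-\omega_x(V)\to0 .
\end{equation}
Let $p_x,p_y,p_z$ be their images under $\xi$. By \eqref{adapted} and Gronwall's inequality,
\begin{equation}\label{gron}
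|p_y-p_z|\le C\rho\,|p_z| .
\end{equation}
This is the only use of adaptedness.

Define a number $\kappa$ and an antisymmetric matrix $W$ by
$$
\kappa:=\frac{|a|^\e}{\e},\qquad\la Wb,c\ra:=\tfrac12\,\omega_z([X_b,X_c]).
$$
They satisfy
\begin{equation}\label{sizes}
|a|/\e\le\kappa\le1/\e,\qquad\|W\|\le C\rho/\e .
\end{equation}
Taylor expansion in $a$ gives, as vectors at $z$,
$$
\partial_{a_i}\big(e^{X_a}x\big)=X_i-\tfrac12[X_a,X_i]+O(|a|^2),\qquad
(e^{X_a})_*X_i=X_i-[X_a,X_i]+O(|a|^2).
$$
Apply $\omega_z$ to both formulas. Since $\partial_{a_i}\Xi=0$, the first left hand side becomes $\kappa a_i$. By \eqref{sizes}, the error terms become $O(\rho|a|^2/\e)=O(\rho\kappa|a|)$. Thus
$$
\kappa a=p_z-Wa+O(\rho\kappa|a|),\qquad p_x=p_z-2Wa+O(\rho\kappa|a|).
$$
The vectors $(\kappa\pm W)a$ have the same length $\ell=(\kappa^2|a|^2+|Wa|^2)^{1/2}\ge\kappa|a|$. Using \eqref{gron}, we conclude that
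\begin{equation}\label{grad}
p_y=(\kappa+W)a+O(\rho\ell),\qquad p_x=(\kappa-W)a+O(\rho\ell).
\end{equation}
For small $\e$, it follows that $p_x$ and $p_y$ both vanish if $a=0$, and are both nonzero otherwise.

\medskip\noindent{\bf Step 3.\ (Second derivatives).}
For $|b|,|c|\le1$ consider the curve
$$
x(s):=e^{sX_b}x,\qquad y(s):=e^{sX_c}y,\qquad a(s):=a+s(c-b).
$$
We claim that, along this curve and at $s=0$,
\begin{equation}\label{second}
\frac{d^2}{ds^2}\,\Xi\le(1+\e)\kappa|c-b|^2-2\la Wb,c\ra+C\rho^2/\e .
\end{equation}
The hessian of the second term of \eqref{Xi} is at most $(1+\e)\kappa I$, so only the first term needs discussion.

Put $w(s):=y(s)-e^{X_{a(s)}}x(s)$. The vectors $w(0),\dot w(0),\ddot w(0)$ are smooth functions of $(x,y,a,b,c)$. When $y=x$ and $a=0$ they equal $0$, $0$ and $-[X_b,X_c](x)$, because
$$
e^{sX_{c-b}}e^{sX_b}x=e^{sX_c}x+\tfrac12s^2[X_b,X_c](x)+O(s^3).
$$
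Since $|x-y|+|a|\le C\rho$, we have at $s=0$
$$
w=O(\rho),\qquad\dot w=O(\rho),\qquad\ddot w=-[X_b,X_c](z)+O(\rho).
$$
Write $\frac12d_g(z,y)^2=\Psi(y,y-z)$. The function $\Psi(y,w)$ is smooth and vanishes to second order on $\{w=0\}$. At our point $D_w\Psi=\e\omega_z$. The chain rule gives
$$
\frac{d^2}{ds^2}\Psi(y(s),w(s))=D_w\Psi\cdot\ddot w+O\big(|w|^2+|\dot w|^2\big)=-2\e\la Wb,c\ra+O(\rho^2),
$$
which proves \eqref{second}.

\medskip\noindent{\bf Step 4.\ (The viscosity inequalities).}
Eliminate $a$ by Lemma \ref{lem:elim}, applied to the function $u(y)-v(x)$, and then apply Lemma \ref{lem:sums}. Take $\mu=\e$ in both. We obtain limiting test functions $\varphi$ for $u$ at $y$ and $\psi$ for $v$ at $x$, with $d\varphi=\omega_y$ and $d\psi=\omega_x$. Put $A:=X^2\varphi(y)$ and $B:=X^2\psi(x)$. By \eqref{flow}, \eqref{small} and \eqref{second},
\begin{equation}\label{matrix}
\la Ac,c\ra-\la Bb,b\ra\le(1+\e)\kappa|c-b|^2-2\la Wb,c\ra+o(1)
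\end{equation}
uniformly for $|b|,|c|\le1$. By Definition \ref{def:sub} and \eqref{drift},
$$
f_1(y,u(y))-f_2(x,v(x))\le\overline F(p_y,A)-\underline F(p_x,B)+o(1).
$$
It remains to show that
\begin{equation}\label{goal}
\overline F(p_y,A)-\underline F(p_x,B)\le o(1).
\end{equation}

\medskip\noindent{\bf Step 5.\ (The characteristic case).}
If $a=0$, then $\kappa=0$ and $p_x=p_y=0$. Taking $b=0$ in \eqref{matrix} gives $A\le o(1)I$, and taking $c=0$ gives $B\ge-o(1)I$. This proves \eqref{goal}.

\medskip\noindent{\bf Step 6.\ (The rotation).}
If $a\ne0$, then $\kappa>0$, and the Cayley transform
$$
R_0:=(\kappa-W)^{-1}(\kappa+W)
$$
is an orthogonal matrix which takes $(\kappa-W)a$ to $(\kappa+W)a$. Put $\nu_x:=p_x/|p_x|$ and $\nu_y:=p_y/|p_y|$. By \eqref{grad}, $|\nu_y-R_0\nu_x|\le C\rho$. Hence there is $R\in O(m)$ with
$$
R\nu_x=\nu_y,\qquad\|R-R_0\|\le C\rho .
$$
Let $|b|=1$ and $c:=Rb$, and put
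$$
E:=\kappa(c-b)-W(c+b)=(\kappa-W)(R-R_0)b .
$$
Then $|E|\le C\rho(\kappa+\|W\|)$. By \eqref{sizes},
$$
\kappa|c-b|\le2\|W\|+|E|\le C\rho/\e .
$$
Since $W$ is antisymmetric, $\la W(c+b),c-b\ra=2\la Wb,c\ra$. Therefore
$$
\kappa|c-b|^2-2\la Wb,c\ra=\la E,c-b\ra\le C\rho\big(\kappa|c-b|+2\|W\|\big)\le C\rho^2/\e .
$$
Also $\e\kappa|c-b|^2\le C\rho$. So \eqref{matrix} and \eqref{small} give $R^TAR\le B+o(1)I$. By (I) and (P),
$$
F(\nu_y,A)=F(\nu_x,R^TAR)\le F(\nu_x,B)+o(1),
$$
which is \eqref{goal}.
\end{proof}

\begin{rem}[The exponent]
With the exponent $2$ in \eqref{Xi}, the number $\kappa$ does not vanish at $a=0$, and Step 5 fails. With a fixed exponent $2+\eta$, such as the customary $4$, Step 6 leaves the term $\eta\kappa|c-b|^2$. This has size $\eta\|W\|$ when $\kappa$ is comparable to $\|W\|$. For this reason the exponent must exceed $2$ and tend to $2$.
\end{rem}

\subsection{Comparison and the level set flow}

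\begin{thm}[The General Comparison Theorem]\label{thm:general}
Suppose that $M$ has an adapted metric, that $F$ is isotropic, and that $\Omega\subset\subset M$.
\begin{itemize}
\item[(a)] Let $u\in\USC(\Ob\times[0,T))$ be a subsolution of \eqref{peq} in $\Omega\times(0,T)$, and let $v\in\LSC(\Ob\times[0,T))$ be a supersolution. If $u\le v$ on $(\Ob\times\{0\})\cup(\partial\Omega\times[0,T))$, then $u\le v$ on $\Omega\times(0,T)$.
\item[(b)] Comparison holds for \eqref{eq} on $\Omega$ if $f(x,r)$ is strictly increasing in $r$.
\end{itemize}
\end{thm}

\begin{proof}
Part (b) is immediate from Theorem \ref{thm:max}.

For (a), suppose that $u>v$ somewhere. After decreasing $T$ slightly, we may assume that $u$ and $v$ are semicontinuous on $\Ob\times[0,T]$. Put $u_\delta:=u-\delta/(T-t)$, with the value $-\infty$ at $t=T$. This is a subsolution of \eqref{eq} in $\Omega\times(0,T)$, with drift $V-\partial_t$ and right hand side $\delta/T^2$. For small $\delta>0$, the function $u_\delta-v$ has a positive maximum and is nonpositive on the whole boundary. Theorem \ref{thm:max} gives $\delta/T^2\le0$, a contradiction.
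\end{proof}

With comparison available, the standard arguments of \cite{CGG91,ES91} apply.

\begin{thm}[The Level Set Flow]\label{thm:flow}
Let $M$ be either a Lie group on which the $X_i$ and $V$ are left invariant, or a compact manifold with an adapted metric. Let $u_0\in C(M)$ be constant outside a compact set. Then \eqref{MCF} has exactly one viscosity solution $u\in C(M\times[0,\infty))$ with initial value $u_0$ which, for each $T$, is constant outside a compact subset of $M\times[0,T]$. The set $\{u>0\}$ depends only on $\{u_0>0\}$, and $\{u<0\}$ depends only on $\{u_0<0\}$.
\end{thm}

\begin{proof}
Uniqueness follows from Theorem \ref{thm:general}. For the rest we use the usual definition from Remark \ref{rem:usual}.

If $\theta$ is continuous and nondecreasing, then $u\mapsto\theta(u)$ preserves subsolutions and supersolutions. For smooth $\theta$ with $\theta'>0$ this holds because
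$$
X^2\theta(\varphi)=\theta'X^2\varphi+\theta''\,X\varphi\otimes X\varphi,
$$
and the last term does not affect the operator. The general case follows by uniform approximation.

For existence we may assume that $u_0$ has compact support. Choose $u_\delta\in C_c^\infty(M)$ with $|u_\delta-u_0|\le\delta$. For $C_\delta$ large, $u_\delta\pm(\delta+C_\delta t)$ are upper and lower barriers. On a noncompact group, convolve the distance from the identity in a left invariant metric with a bump function. This gives a smooth proper function $\varrho\ge0$ whose left invariant derivatives of orders one and two are bounded. For $C$ large, $\pm(C+Ct-\varrho)^+$ are further barriers. Perron's method \cite{CGG91,CIL92} gives a function $u$ between all these barriers whose semicontinuous envelopes $u^*$ and $u_*$ are a subsolution and a supersolution. Both envelopes equal $u_0$ at $t=0$, and both have compact support for $t\le T$. Theorem \ref{thm:general} gives $u^*\le u_*$, so $u$ is continuous.

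Finally, let $v$ be the solution with initial value $v_0$, where $\{u_0>0\}\subset\{v_0>0\}$. The image of $(u_0,v_0)$ is compact. Hence $u_0\le\theta(v_0)$ for some continuous nondecreasing $\theta$ which vanishes on $(-\infty,0]$. By comparison $u\le\theta(v)$, and so $\{u>0\}\subset\{v>0\}$. The same argument applies to $-u$ and $-v$.
\end{proof}

\section{Failure of Comparison without an Adapted Metric}

Consider the fields
\begin{equation}\label{fields}
X_1:=\partial_y,\qquad X_2:=\partial_\theta+(z+y^2)\partial_z\qquad\text{on }S^1\times\R^2,
\end{equation}
and their projections $\partial_y$ and $(z+y^2)\partial_z$ to $\R^2$. Both systems satisfy H\"ormander's condition, since $[X_1,[X_1,X_2]]=2\partial_z$. We take either $V=0$ or $V=X_2$. The second choice corresponds to Lebesgue measure.

\begin{thm}[Failure of Comparison]\label{thm:fail}
For equation \eqref{MCF}, with the usual notion of viscosity solution, the following hold.
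\begin{itemize}
\item[(a)] On $S^1\times\R^2$, comparison holds on $\Omega\times(0,T)$ for every bounded $\Omega$ whose closure misses some plane $\{\theta=\theta_0\}$.
\item[(b)] It fails for $\Omega=S^1\times\{|y|<\frac15,\ |z|<1\}$ and $T=2$.
\item[(c)] On $\R^2$, it fails on every sufficiently small disc about the origin, with $T=2$.
\end{itemize}
\end{thm}

\begin{proof}
Off the plane $\{\theta=\theta_0\}$, the field $Z=e^\theta\partial_z$ is well defined, commutes with $X_1$ and $X_2$, and is transverse to them. So (a) follows from Proposition \ref{prop:Z} and Theorem \ref{thm:general}.

For (b), we show that the circle $\Gamma:=\{y=z=0\}$ can stand still while a moving surface reaches it in finite time. Since $m=2$, the subsolution condition says that for each upper test function $\varphi$ there is a unit vector $\tau\perp X\varphi$ with
\begin{equation}\label{tau}
\varphi_t\le\la X^2\varphi\,\tau,\tau\ra+V\varphi .
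\end{equation}
For supersolutions and lower test functions the inequality is reversed.

\medskip\noindent{\bf Step 1.\ (The subsolution).}
Let $u:=1$ on $\Gamma\times[0,2)$ and $u:=0$ elsewhere. The circle $\Gamma$ is an orbit of $X_2$. So an upper test function at a point of $\Gamma\times(0,2)$ has $\varphi_t=0$, $X_2\varphi=0$ and $X_2X_2\varphi\ge0$. Thus \eqref{tau} holds with $\tau=(0,1)$. Elsewhere $u$ is locally constant.

\medskip\noindent{\bf Step 2.\ (The moving surface).}
For $0\le t<1$ and $|y|\le\frac15$ put
$$
h:=\Big(\frac{1-t}{50}\Big)^3,\qquad r:=\sqrt{h+y^2}\in\big(0,\tfrac14\big],\qquad w:=h-r^3-z,\qquad c:=z+y^2 .
$$
Then
$$
Xw=(-3ry,\,-c),\qquad X^2w=\begin{pmatrix}-3r-3y^2/r&-y\\-y&-c\end{pmatrix}.
$$
On $\{w=0\}$ we have $c=r^2(1-r)\in[\frac12r^2,r^2]$. For a unit vector $\tau\perp Xw$ we find there
\begin{align*}
\la X^2w\,\tau,\tau\ra&=\frac{-3c^2(r+y^2/r)+6rcy^2-9r^2y^2c}{c^2+9r^2y^2}
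=-\frac{3cr\,\big[(1-2r)h+r^3\big]}{c^2+9r^2y^2}\\
&\le-\frac3{40}\cdot\frac{h+r^3}{r}\le-\frac3{40}\,h^{2/3}.
\end{align*}
On the other hand, $w_t=h'(1-\frac32r)\ge h'=-\frac3{50}h^{2/3}$, and $Vw\le0$. Hence
\begin{equation}\label{wsuper}
w_t\ge\la X^2w\,\tau,\tau\ra+Vw\qquad\text{on }\{w=0\}.
\end{equation}

\medskip\noindent{\bf Step 3.\ (The supersolution).}
Let $\Sigma$ be the closure of $\{w\le0,\ t<1\}$ in $\Ob\times[0,2)$. Put $v:=0$ on $\Sigma$ and $v:=1$ elsewhere.

Let $\varphi$ be a lower test function at a point where $w=0$ and $t<1$. Its restriction to $\{w\le0\}$ has a local maximum there. So $d\varphi=k\,dw$ in space-time for some $k\ge0$, and the hessian of $\varphi-kw$ is nonpositive on $\ker dw$. This kernel contains $X_\tau$. Thus \eqref{wsuper} gives the reverse of \eqref{tau}. At the other points with $t<1$, the function $v$ is locally constant. So $v$ is a supersolution for $t<1$.

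The functions $\min\{v+\delta/(1-t),1\}$, extended by $1$ to $t\ge1$, are then supersolutions in $\Omega\times(0,2)$. The lower semicontinuous envelope of their infimum over $\delta>0$ is $v$. Hence $v$ is a supersolution in $\Omega\times(0,2)$.

\medskip
For $t<1$ we have $w=h-h^{3/2}>0$ on $\Gamma$. Therefore $u\le v$ on the parabolic boundary. But $\Gamma\times\{1\}\subset\Sigma$, and there $u=1$ and $v=0$. This proves (b).

The same functions prove (c), with $\Gamma$ replaced by the origin, which is a zero of the projected field $X_2$.
\end{proof}

\section{The Comparison Principle for the Infinite Laplacian}

In this section we assume H\"ormander's condition. A \emph{subsolution} is a function $u\in\USC$ with $\Delta_\infty\varphi\ge0$ for all upper test functions, and $v$ is a \emph{supersolution} if $-v$ is a subsolution.

Call the system \emph{complete} if the $X_i$ are bounded in some complete Riemannian metric. For questions about a fixed $\Omega\subset\subset M$ this is no restriction, since we may multiply the $X_i$ by a positive function equal to $1$ near $\Ob$. We assume completeness until Theorem \ref{thm:inf}.

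The Carnot--Carath\'eodory distance $d(x,y)$ is the infimum of $\int|\alpha|\,dt$ over the paths $\dot\gamma=X_{\alpha(t)}(\gamma)$ from $x$ to $y$. It is finite and induces the topology of $M$. Its closed balls $\overline B_r(x)$ are compact. The infimum is attained by a control with $|\alpha|=1$. For these facts see \cite[Chapter 3]{ABB20}.

\begin{defn}
A function $u\in\USC(\Omega)$ \emph{satisfies comparison with cones from above} if, for every open $D\subset\subset\Omega$, every $x_0\in M\setminus D$ and every $k\ge0$, the function $u-k\,d(x_0,\cdot)$ attains its maximum over $\overline D$ on $\partial D$.
\end{defn}

The function $d(x_0,\cdot)$ need not have smooth upper supports, because of abnormal geodesics. We get around this by letting the vertex of the cone move at a smooth cost. That such a cost, carried along an optimal path, supports the value function from above is a familiar fact in optimal control \cite{CS04}.

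\begin{prop}\label{prop:cones}
Every subsolution satisfies comparison with cones from above.
\end{prop}

\begin{proof}
Suppose that this fails for some $D$, $x_0$ and $k$. Put $\phi(r):=kr+\delta(1-e^{-r})$, so that $\phi'>0$ and $\phi''<0$. For small $\delta>0$, the maximum of $u-\phi(d(x_0,\cdot))$ over $\overline D$ still exceeds its maximum over $\partial D$.

\medskip\noindent{\bf Step 1.\ (Freeing the vertex).}
Let $P_0\ge0$ be smooth, zero only at $x_0$, and at least $1$ outside a compact set. Put $P:=P_0/\e$ and
$$
v_\e(y):=\inf_{z\in M}\big[P(z)+\phi(d(z,y))\big].
$$
This function is continuous. For small $\e$ and $y\in\overline D$ the infimum is attained, and the minimizers tend to $x_0$ uniformly as $\e\to0$. So $v_\e\to\phi(d(x_0,\cdot))$ uniformly on $\overline D$. Hence, for small $\e$, the maximum points of $u-v_\e$ over $\overline D$ lie in a fixed compact subset of $D$.

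Since $x_0\notin D$, we can fix $\e$, a maximum point $\bar y\in D$, and a minimizer $\bar z$ for $v_\e(\bar y)$ with $L:=d(\bar z,\bar y)>0$. Let $\gamma:[0,L]\to M$ be a shortest path from $\bar z$ to $\bar y$, with control $|\alpha|=1$. Let $\Theta_t$ be the flow of $X_{\alpha(t)}$ from time $0$ to time $t$. Put
$$
P^t:=P\circ\Theta_t^{-1},\qquad\omega(t):=dP^t(\gamma(t)).
$$

\medskip\noindent{\bf Step 2.\ (The optimal path is smooth).}
Let $\eta:[0,L]\to\R^m$ be bounded and measurable. Let $z_\sigma$ be the starting point of the path which has control $\alpha+\sigma\eta$ and ends at $\bar y$. Then $P(z_\sigma)+\phi\big(\int|\alpha+\sigma\eta|\big)$ has a minimum at $\sigma=0$. By variation of constants,
$$
\frac{dz_\sigma}{d\sigma}\Big|_{\sigma=0}=-\int_0^L(d\Theta_t)^{-1}X_{\eta(t)}(\gamma(t))\,dt .
$$
Therefore $\int_0^L\la\phi'(L)\alpha-\xi(\omega),\eta\ra\,dt=0$ for all $\eta$, that is,
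\begin{equation}\label{PMP}
\xi(\omega(t))=\phi'(L)\,\alpha(t)\qquad\text{for almost every }t.
\end{equation}
In coordinates, $\dot\gamma=X_\alpha(\gamma)$ and $\dot\omega=-\omega\,DX_\alpha(\gamma)$. By \eqref{PMP} this is a smooth autonomous system for $(\gamma,\omega)$. So $\alpha$ may be taken smooth on $[0,L]$, and then \eqref{PMP} holds for all $t$. Extend $\alpha$ a little beyond $L$ as a smooth unit vector, and extend $\gamma$, $\Theta_t$ and $P^t$ accordingly.

\medskip\noindent{\bf Step 3.\ (The test function).}
By \eqref{PMP}, $\omega(L)(\dot\gamma(L))=\phi'(L)>0$, so $\dot\gamma(L)\ne0$. Choose a smooth function $\tau$ near $\bar y$ with $\tau(\gamma(t))=t$ for $t$ near $L$, and define
$$
\varphi(y):=P^{\tau(y)}(y)+\phi(\tau(y)).
$$
Since $d(\Theta_t^{-1}y,y)\le t$, we have $\varphi\ge v_\e$, with equality at $\bar y$. So $\varphi$ is an upper test function for $u$ at $\bar y$.

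Differentiating $P^t(\gamma(t))=P(\bar z)$ gives $\partial_tP^t(\bar y)=-\phi'(L)$ at $t=L$. The terms containing $d\tau$ therefore cancel in $d\varphi(\bar y)$, and
$$
X\varphi(\bar y)=\xi(\omega(L))=\phi'(L)\,\alpha(L).
$$
Now differentiate $\varphi(\gamma(t))=P(\bar z)+\phi(t)$ twice at $t=L$:
$$
\phi''(L)=\la X^2\varphi\,\alpha,\alpha\ra+\la X\varphi,\dot\alpha\ra .
$$
The last term vanishes because $\la\alpha,\dot\alpha\ra=0$. Hence $\Delta_\infty\varphi(\bar y)=\phi'(L)^2\phi''(L)<0$, a contradiction.
\end{proof}

The next lemma is the argument of \cite{AS10}. We repeat it to check that it applies to our metric and to semicontinuous functions.

\begin{lem}\label{lem:AS}
Let $\Omega\subset\subset M$ have nonempty boundary. Suppose that $u,-v\in\USC(\Ob)$ satisfy comparison with cones from above in $\Omega$. If $u\le v$ on $\partial\Omega$, then $u\le v$ on $\Omega$.
\end{lem}

\begin{proof}
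Suppose that $u(x_*)>v(x_*)$. Replacing $u$ by $\max\{u,-C\}$ and $v$ by $\min\{v,C\}$, with $C$ large, we may assume that both are bounded. For $x\in\Omega$ with $d(x,\partial\Omega)\ge r$ put $u^r(x):=\max_{\overline B_r(x)}u$ and $v_r(x):=\min_{\overline B_r(x)}v$. For any function $w$ put
$$
S^+w(x):=\sup_{\overline B_r(x)}w-w(x),\qquad S^-w(x):=w(x)-\inf_{\overline B_r(x)}w .
$$
Let $d(x,\partial\Omega)>2r$. Comparison with cones on $B_{2r}(x)\setminus\{x\}$ gives $2u^r\le u+u^{2r}$ at $x$. Also $S^+u^r=u^{2r}-u^r$ and $S^-u^r\le u^r-u$. Hence $S^-u^r\le S^+u^r$ at $x$. In the same way, $S^+v_r\le S^-v_r$ at $x$.

For small $r$, the maximum of $u^r-v_r$ is at least $u(x_*)-v(x_*)>0$. By semicontinuity and the boundary inequality, the set $E$ of its maximum points is then a compact subset of $\{d(\cdot,\partial\Omega)>2r\}$. At each point of $E$,
$$
S^+u^r\le S^+v_r\le S^-v_r\le S^-u^r\le S^+u^r,
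$$
so these four numbers are equal.

Let $E'$ be the compact subset of $E$ on which $u^r|_E$ is maximal. Let $x\in E'$, and let $y\in\overline B_r(x)$ attain $S^+u^r(x)$. Then
$$
u^r(y)-u^r(x)=S^+v_r(x)\ge v_r(y)-v_r(x),
$$
so $y\in E$. By the choice of $E'$, this forces $S^+u^r(x)=0$. All four numbers vanish, so $u^r$ and $v_r$ are constant on $\overline B_r(x)$. Thus $E'$ is open as well as compact and nonempty. This is impossible, since $M$ is connected and $\Omega\ne M$.
\end{proof}

\begin{thm}[Comparison for the Infinite Laplacian]\label{thm:inf}
Assume H\"ormander's condition.
\begin{itemize}
\item[(a)] Comparison holds for $\Delta_\infty u=0$ on every $\Omega\subset\subset M$ with nonempty boundary.
\item[(b)] If the system is complete, then $u\in\USC(\Omega)$ is a subsolution if and only if it satisfies comparison with cones from above.
\end{itemize}
\end{thm}

\begin{proof}
Part (a) and one half of (b) follow from Proposition \ref{prop:cones} and Lemma \ref{lem:AS}.

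Conversely, let $u$ satisfy comparison with cones from above. Suppose that $\varphi$ is an upper test function at $x$ with $\varphi(x)=u(x)$ and $\Delta_\infty\varphi(x)<0$. Add $|\cdot-x|^4$ to $\varphi$ in a chart. Then there are a small coordinate ball $B$ about $x$ and $\delta>0$ such that $\Delta_\infty\varphi<0$ on $B$ and $u\le\varphi-\delta$ on $\partial B$. Proposition \ref{prop:cones} applies to $\delta-\varphi$. So Lemma \ref{lem:AS} gives $u(x)\le\varphi(x)-\delta$, a contradiction.
\end{proof}

\begin{rem}
In a length space, a continuous function $u$ is absolutely minimizing Lipschitz if and only if both $u$ and $-u$ satisfy comparison with cones from above \cite{CDP07,PSSW09}. By (b), these functions are exactly the viscosity solutions of $\Delta_\infty u=0$.
\end{rem}

\section{The Comparison Principle for the $q$-Laplacian}

Fix $2\le q<\infty$ and a smooth positive volume on $M$. Put $G(p):=|p|^{q-2}p$ and $\beta_i:=\dv X_i$. The matrix $DG(p)$ is symmetric and nonnegative, and
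$$
\Delta_q\varphi=\tr\big(DG(X\varphi)\,X^2\varphi\big)+\la\beta,G(X\varphi)\ra .
$$
A function $u\in C(\Omega)$ is a \emph{viscosity subsolution} if $\Delta_q\varphi\ge0$ for all upper test functions. It is a \emph{weak subsolution} if $Xu\in L^q_{\rm loc}$ and
\begin{equation}\label{weak}
\int\la G(Xu),X\varphi\ra\le0\qquad\text{for all }0\le\varphi\in C_c^\infty(\Omega).
\end{equation}
Supersolutions are the negatives of subsolutions.

We use Friedrichs' lemma in the following form. If $\varphi$ is continuous with compact support and $X\varphi\in L^q$, then its mollifications $\varphi_\delta$ satisfy $X\varphi_\delta\to X\varphi$ in $L^q$. Nonnegative functions of this kind are therefore admissible in \eqref{weak} and in \eqref{lifted} below.

\begin{thm}[Comparison for the $q$-Laplacian]\label{thm:q}
Let $X_1,\dots,X_m$ be any smooth vector fields.
\begin{itemize}
\item[(a)] A function $u\in C(\Omega)$ is a viscosity subsolution if and only if it is a weak subsolution.
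\item[(b)] Assume H\"ormander's condition, and let $\Omega\subset\subset M$ have nonempty boundary. If $u,v\in C(\Ob)$ are a viscosity subsolution and supersolution with $u\le v$ on $\partial\Omega$, then $u\le v$ on $\Omega$.
\end{itemize}
\end{thm}

\begin{proof}
Let $u$ be a viscosity subsolution. Being a weak subsolution is a local property. So we work in a chart in which the volume is Lebesgue measure, on balls $B\subset\subset B'\subset\subset\Omega$ of diameter less than $1$.

There is $\sigma\in(0,1]$, depending on $q$, such that
\begin{equation}\label{holder}
|G(p+p')-G(p)|+\|DG(p+p')-DG(p)\|\le C(1+|p|)^q|p'|^\sigma\qquad\text{for }|p'|\le1.
\end{equation}
Fix an integer $N$ with $\sigma(N/2-1)\ge q+2$.

\medskip\noindent{\bf Step 1.\ (Lifting to the space of penalties).}
Let $\Pi$ be the space of polynomials in $h\in\R^n$, $n=\dim M$, spanned by the monomials of degrees $2,\dots,N$. Let $\mathcal O\subset\Pi$ be a ball about $|h|^2$, so small that $\pi(h)\ge\frac12|h|^2$ for $\pi\in\mathcal O$ and $|h|\le1$. The function
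$$
h\mapsto\la D\pi(h),\,X_i(x+h)-X_i(x)\ra
$$
vanishes to second order at $h=0$. Let $-Y_i(x,\pi)\in\Pi$ be its Taylor polynomial of degree $N$.

Regard $Y_i$ as a vector field in the variable $\pi$, and put $\widehat X_i:=X_i+Y_i$ on $B\times\mathcal O$. On $B\times\mathcal O\times\overline{B'}$ define
$$
K(x,\pi,y):=\pi(y-x),\qquad D_i:=\widehat X_i+X_i^{(y)},
$$
where $X_i^{(y)}$ acts in the variable $y$. By construction $D_iK$ is a Taylor remainder, which vanishes to order $N+1$ on $\{y=x\}$. Hence
\begin{equation}\label{invariant}
|D_iK|+|D_iD_jK|\le C|y-x|^N .
\end{equation}

\medskip\noindent{\bf Step 2.\ (Sup convolution).}
For $\zeta=(x,\pi)\in B\times\mathcal O$ put
$$
U_\e(\zeta):=\max_{y\in\overline{B'}}\big[u(y)-K(\zeta,y)/\e\big].
$$
Any maximizer satisfies $|y-x|\le C\sqrt\e$, and so it lies in $B'$ for small $\e$. We have $U_\e(x,\pi)\ge u(x)$, and $U_\e\to u$ uniformly. Moreover, $U_\e$ is Lipschitz and semiconvex, with constants $C/\e$. By Alexandroff's theorem,
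$$
p:=\widehat XU_\e\qquad\text{and}\qquad A:=\widehat X^2U_\e
$$
are defined almost everywhere. They satisfy $|p|\le C/\e$, and the integral of $\|A\|$ over any compact set is $O(1/\e)$.

Let $\zeta=(x,\pi)$ be a point of twice differentiability, with Taylor polynomial $T$ and maximizer $y$. Put $\mu:=\e^{N/2-1}$. The function
$$
(y',\zeta')\mapsto u(y')-\big[K(\zeta',y')/\e+T(\zeta')+\mu|\zeta'-\zeta|^2\big]
$$
has a local maximum at $(y,\zeta)$. Eliminate $\zeta'$ by Lemma \ref{lem:elim}, and use the integral curves of the fields $\sum b_iD_i$. By \eqref{invariant}, the resulting upper test function $\Phi$ for $u$ at $y$ satisfies
$$
|X\Phi(y)-p|\le C\mu,\qquad X^2\Phi(y)\le A+C\mu I .
$$
Now use $\Delta_q\Phi(y)\ge0$, together with $DG\ge0$, \eqref{holder} and $|\beta(y)-\beta(x)|\le C\sqrt\e$. Since $\e^{-q}\mu^\sigma\le\e^2$, we obtain almost everywhere
\begin{equation}\label{ae}
\tr(DG(p)A)+\la\beta(x),G(p)\ra\ge-E_\e-C\sqrt\e\,|p|^{q-1},
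\end{equation}
where $E_\e:=C\e^2(1+\|A\|)\to0$ in $L^1_{\rm loc}$.

\medskip\noindent{\bf Step 3.\ (Integration by parts).}
Let $0\le\varphi\in C_c^\infty(B\times\mathcal O)$. For smooth $U$,
$$
-\int\sum_iG_i(\widehat XU)\big(\widehat X_i\varphi+\varphi\dv\widehat X_i\big)=\int\varphi\,\tr\big(DG(\widehat XU)\widehat X^2U\big).
$$
Apply this to mollifications of $U_\e$. Their gradients are bounded, their hessians are bounded below, and both converge almost everywhere. By Fatou's lemma, the identity becomes the inequality $\ge$ for $U_\e$. Since $\dv\widehat X_i=\beta_i+\dv_\pi Y_i$, the estimate \eqref{ae} gives
\begin{equation}\label{lifted}
\int\sum_iG_i(p)\big(\widehat X_i\varphi+\varphi\dv_\pi Y_i\big)\le\int\varphi\,\big(E_\e+C\sqrt\e\,|p|^{q-1}\big).
\end{equation}

\medskip\noindent{\bf Step 4.\ (The limit).}
Let $\chi\in C_c^\infty(B\times\mathcal O)$ with $0\le\chi\le1$. Taking $\varphi=(U_\e-\min_{\overline{B'}}u)\chi^q$ in \eqref{lifted} gives
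$$
\int\chi^q|p|^q\le C\int\chi^{q-1}|p|^{q-1}+C .
$$
So $p$ is bounded in $L^q_{\rm loc}$ as $\e\to0$. Since $u$ does not depend on $\pi$, we have $\widehat Xu=Xu$ as distributions. Hence $Xu\in L^q_{\rm loc}(B)$, and $p\to Xu$ weakly.

Next take $\varphi=(U_\e-u)\chi$ in \eqref{lifted}. Uniform convergence gives
$$
\limsup_{\e\to0}\int\chi\,\la G(p),p-Xu\ra\le0 .
$$
By weak convergence we may replace $G(p)$ here by $G(p)-G(Xu)$. Since
\begin{equation}\label{mono}
\la G(p)-G(p'),p-p'\ra\ge c_q|p-p'|^q\qquad\text{with }c_q>0,
\end{equation}
it follows that $p\to Xu$ strongly in $L^q_{\rm loc}$.

Finally take $\varphi=\varphi_1(x)\varphi_2(\pi)$, with $\varphi_1,\varphi_2\ge0$ and $\int\varphi_2=1$, and let $\e\to0$ in \eqref{lifted}. We get
$$
\int\sum_iG_i(Xu)\big(\varphi_2\,X_i\varphi_1+\varphi_1\dv_\pi(\varphi_2Y_i)\big)\,dx\,d\pi\le0 .
$$
The second term integrates to zero in $\pi$, because $G(Xu)$ does not depend on $\pi$. What remains is \eqref{weak}.

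\medskip\noindent{\bf Step 5.\ (The converse, and comparison).}
Let $u$ be a weak subsolution. Suppose that $\psi$ is an upper test function at $x$ with $\Delta_q\psi(x)<0$. We may assume that $u-\psi$ has a strict maximum $0$ at $x$, on a closed ball where $\Delta_q\psi<0$. For small $\delta>0$, the function $\varphi:=(u-\psi+\delta)^+$ has compact support in the open ball, and
$$
\int\la G(Xu)-G(X\psi),X\varphi\ra\le\int\varphi\,\Delta_q\psi<0 .
$$
This contradicts \eqref{mono}, and (a) is proved.

For (b), let $\delta>0$. The function $\varphi:=(u-v-\delta)^+$ has compact support in $\Omega$. By (a), we have $\int\la G(Xu)-G(Xv),X\varphi\ra\le0$, and so $X\varphi=0$ by \eqref{mono}. Extend $\varphi$ by zero to $M$. It is continuous, and constant along the orbits of each $X_i$. By the Chow--Rashevskii theorem it is constant on $M$, and hence zero. Now let $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}

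\bibitem{ABB20} A. Agrachev, D. Barilari and U. Boscain, \emph{A Comprehensive Introduction to Sub-Riemannian Geometry}, Cambridge University Press, 2020.

\bibitem{AS10} S.N. Armstrong and C.K. Smart, An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions, \emph{Calc. Var. Partial Differential Equations} 37 (2010).

\bibitem{BB01} G. Barles and J. Busca, Existence and comparison results for fully nonlinear degenerate elliptic equations without zeroth-order term, \emph{Comm. Partial Differential Equations} 26 (2001).

\bibitem{BC19} E. Baspinar and G. Citti, Uniqueness of viscosity mean curvature flow solution in two sub-Riemannian structures, \emph{SIAM J. Math. Anal.} 51 (2019).

\bibitem{Bi02} T. Bieske, On $\infty$-harmonic functions on the Heisenberg group, \emph{Comm. Partial Differential Equations} 27 (2002).

\bibitem{Bi05} T. Bieske, Lipschitz extensions on generalized Grushin spaces, \emph{Michigan Math. J.} 53 (2005).

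\bibitem{Bi06} T. Bieske, Equivalence of weak and viscosity solutions to the $p$-Laplace equation in the Heisenberg group, \emph{Ann. Acad. Sci. Fenn. Math.} 31 (2006).

\bibitem{Bi12} T. Bieske, A sub-Riemannian maximum principle and its application to the $p$-Laplacian in Carnot groups, \emph{Ann. Acad. Sci. Fenn. Math.} 37 (2012).

\bibitem{BB26} T. Bieske and F. Bowen, Viscosity solutions in Martinet spaces, arXiv:2601.19864 (2026).

\bibitem{CS04} P. Cannarsa and C. Sinestrari, \emph{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}, Birkh\"auser, 2004.

\bibitem{CC09} L. Capogna and G. Citti, Generalized mean curvature flow in Carnot groups, \emph{Comm. Partial Differential Equations} 34 (2009).

\bibitem{CDP07} T. Champion and L. De Pascale, Principles of comparison with distance functions for absolute minimizers, \emph{J. Convex Anal.} 14 (2007).

\bibitem{CGG91} Y.-G. Chen, Y. Giga and S. Goto, Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations, \emph{J. Differential Geom.} 33 (1991).

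\bibitem{CHLP} M. Cirant, F.R. Harvey, H.B. Lawson, Jr. and K.R. Payne, Comparison principles by monotonicity and duality for constant coefficient nonlinear potential theory and PDEs, arXiv preprint, September 2020.

\bibitem{CS06} G. Citti and A. Sarti, A cortical based model of perceptual completion in the roto-translation space, \emph{J. Math. Imaging Vision} 24 (2006).

\bibitem{CEG01} M.G. Crandall, L.C. Evans and R.F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, \emph{Calc. Var. Partial Differential Equations} 13 (2001).

\bibitem{CIL92} M.G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{DDR10} N. Dirr, F. Dragoni and M. von Renesse, Evolution by mean curvature flow in sub-Riemannian geometries: a stochastic approach, \emph{Commun. Pure Appl. Anal.} 9 (2010).

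\bibitem{ES91} L.C. Evans and J. Spruck, Motion of level sets by mean curvature I, \emph{J. Differential Geom.} 33 (1991).

\bibitem{FLM14} F. Ferrari, Q. Liu and J.J. Manfredi, On the horizontal mean curvature flow for axisymmetric surfaces in the Heisenberg group, \emph{Commun. Contemp. Math.} 16 (2014).

\bibitem{Il92} T. Ilmanen, Generalized flow of sets by mean curvature on a manifold, \emph{Indiana Univ. Math. J.} 41 (1992).

\bibitem{Is95} H. Ishii, On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions, \emph{Funkcial. Ekvac.} 38 (1995).

\bibitem{Je93} R. Jensen, Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient, \emph{Arch. Rational Mech. Anal.} 123 (1993).

\bibitem{JJ12} V. Julin and P. Juutinen, A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation, \emph{Comm. Partial Differential Equations} 37 (2012).

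\bibitem{JLM01} P. Juutinen, P. Lindqvist and J.J. Manfredi, On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation, \emph{SIAM J. Math. Anal.} 33 (2001).

\bibitem{PSSW09} Y. Peres, O. Schramm, S. Sheffield and D.B. Wilson, Tug-of-war and the infinity Laplacian, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{Wa07} C. Wang, The Aronsson equation for absolute minimizers of $L^\infty$-functionals associated with vector fields satisfying H\"ormander's condition, \emph{Trans. Amer. Math. Soc.} 359 (2007).

\end{thebibliography}

\end{document}
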